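# Wightman fields and local observables in the sinh-Gordon model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bostelmann and Cadamuro showed that the form factors of the massive Ising model define closable operators affiliated with the local von Neumann algebras. They left the sinh-Gordon model open. We settle that case at every coupling, with stronger conclusions. The elementary field and all exponential fields obey explicit polynomial energy bounds and satisfy the Wightman axioms. The form factor series of all their correlation functions converge as tempered distributions. The smeared fields are affiliated with the local algebras, and the vacuum is cyclic for every double cone, however small.

## 1. Introduction

We study the integrable model in 1+1 dimensions with one particle of mass 1 and scattering function

$$S(\zeta)=\frac{\sinh\zeta-ia}{\sinh\zeta+ia},\qquad a>0. \tag{1}$$

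For $a\le1$ this is the sinh-Gordon model. For $a>1$ it is the staircase model.

**Previous results.** To my knowledge, the best results so far are the following.

- Bostelmann and Cadamuro [1, Thm. 5.6, Cor. 5.8] treat $S=-1$. They construct fields, smeared with Jaffe-class test functions, as closed operators affiliated with the local algebras. They prove cyclicity and duality, but obtain no invariant domain and no products of fields. The sinh-Gordon case is posed as a problem in [1, §6.3] and [3].
- Lechner [4] and Alazzawi–Lechner [5] show, for a class of models including (1), that the vacuum is cyclic for double cones above a minimal size. Their method gives no explicit local operators.
- Kozlowski [6] proves convergence of the sinh-Gordon form factor series for two-point functions at spacelike separation.
- Kozlowski and Simon [7] compute the terms of the multipoint series. They record that convergence is open for three or more points, and for two points at timelike separation. In [8] they verify the Wightman axioms assuming convergence.

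**What is new.** For every $a>0$ we prove a bound on the pointlike exponential fields that is uniform in the particle number (Theorem 1). It has three consequences (Theorem 2):

1. The programme of [1] is carried out for (1), with arbitrary smooth test functions and a common invariant domain.
2. For the elementary and exponential fields, all multipoint series converge and the Wightman axioms hold unconditionally.
3. Cyclicity of the vacuum holds without the minimal size required in [4, 5].

**Method.** We write the full matrix elements of an exponential field, including the disconnected terms, as inner products of coherent states in an auxiliary boson Fock space. The exponential field with exponent zero is the identity operator, and this determines the norms of the relevant vectors exactly. An imaginary exponent amounts to inserting a unitary Weyl operator. All other exponents follow from periodicity and the three-lines theorem.

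The form factors are those of [9, 10], in the form found by Lukyanov [11] and Brazhnikov–Lukyanov [12]; see also [13]. Our coherent states are modelled on their vertex operators. Cauchy determinants were used to handle the boundary values in [7]. The passage from energy bounds to smeared fields is standard; compare [14].

## 2. Setting and results

### 2.1 Hilbert space and local algebras

We follow [1, §2]. Let $\mathcal H=\bigoplus_{n\ge0}\mathcal H_n$, where $\mathcal H_0=\mathbb C\Omega$ and $\mathcal H_n$ consists of the $\psi\in L^2(\mathbb R^n)$ with

$$\psi(\dots,\theta_j,\theta_{j+1},\dots)=S(\theta_{j+1}-\theta_j)\,\psi(\dots,\theta_{j+1},\theta_j,\dots). \tag{2}$$

Inner products are antilinear in the first argument, and $P_n$ projects onto $\mathcal H_n$. Put $p(\theta)=\sum_j(\cosh\theta_j,\sinh\theta_j)$ and $E(\theta)=\sum_j\cosh\theta_j$. The translation $U(x)$ multiplies by $e^{ip(\theta)\cdot x}$, and boosts shift all rapidities. The Hamiltonian $H$ multiplies by $E$, so the number operator satisfies $N\le H$. Write $\Lambda=1+H$.

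We use three subspaces.

- $\mathcal D=\bigcap_s\operatorname{dom}\Lambda^s$, with the Fréchet topology of the norms $\|\Lambda^s\cdot\|$.
- $\mathcal D_0$, the vectors with finitely many nonzero components, each in $C_c^\infty$.
- $\mathcal H(L)$, the vectors whose $n$-th component is supported in $[-L,L]^n$ for every $n$.

The orthogonal projection $L^2(\mathbb R^n)\to\mathcal H_n$ preserves $C_c^\infty((-L,L)^n)$. Hence $\mathcal D_0$ is dense in $\mathcal D$, and $\mathcal D_0\cap\mathcal H(L)$ is dense in $\mathcal H(L)$.

Let $(z(\eta)\psi)_n(\theta)=\sqrt{n+1}\,\psi_{n+1}(\eta,\theta)$, with adjoint $z^\dagger(\eta)$. Set $\hat f(p)=\int f(x)e^{ip\cdot x}d^2x$ and $f^\pm(\theta)=\hat f(\pm p(\theta))/2\pi$. The wedge-local field is $\phi(f)=z^\dagger(f^+)+z(f^-)$.

The algebra of a left wedge is generated by the unitaries $e^{i\overline{\phi(f)}}$ with $f$ real and supported in that wedge. Its commutant is the algebra of the complementary right wedge. For a double cone $O$, the algebra $\mathcal A(O)$ is the intersection of the algebras of the two wedges whose intersection is $O$.

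This net is isotonous, local and Poincaré covariant. The vector $\Omega$ is cyclic and separating for the wedge algebras, and their modular groups are the corresponding boosts [4], [1, §2.3].

### 2.2 Form factors

Write $a=\cos t$ with $t\in[0,\pi/2)\cup i(0,\infty)$, and put

$$Q=\frac{\pi}{\sqrt{\pi^2/4-t^2}},\qquad h(\zeta)=1+\frac{ia}{\sinh\zeta},\qquad w(k)=\frac{\cosh(\pi k/2)-\cosh(tk)}{2k\sinh(\pi k)\cosh(\pi k/2)} .$$

In the usual parametrization $a=\sin\frac{\pi b^2}{1+b^2}$, one has $Q=b+b^{-1}$. Note that $S(\zeta)=h(-\zeta)/h(\zeta)$ and $h(\zeta\pm i\pi)=h(-\zeta)$. The function $w$ is smooth, even and strictly positive, with

$$w(0)=\frac{\pi}{4Q^2},\qquad w(k)\sim |k|^{-1}e^{-\pi|k|}\quad(|k|\to\infty). \tag{3}$$

The minimal form factor is

$$R(\zeta)=\exp\Big(-\int_{\mathbb R}w(k)e^{\pi k}e^{ik\zeta}\,dk\Big),\qquad 0<\operatorname{Im}\zeta<2\pi. \tag{4}$$

It satisfies $R(2\pi i-\zeta)=R(\zeta)$, $\overline{R(\zeta)}=R(-\bar\zeta)$, $R(i\pi)>0$, and

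$$R(\zeta)R(\zeta+i\pi)h(\zeta)=1. \tag{5}$$

Indeed, at $\zeta=x+i\pi/2$, equation (5) follows from

$$\int\frac{\cosh(\pi k/2)-\cosh (tk)}{k\sinh\pi k}\,e^{ikx}dk=\log\Big(1+\frac{\cos t}{\cosh x}\Big).$$

Both sides are analytic for $|\operatorname{Re}t|<\pi$ and vanish at $t=\pi/2$. Their $t$-derivatives agree by the standard integral $\int\frac{\sinh tk}{\sinh\pi k}e^{ikx}dk=\frac{\sin t}{\cosh x+\cos t}$.

Equation (5) continues $R$ meromorphically to $\mathbb C$ and gives $R(\zeta)=S(\zeta)R(-\zeta)$. It also shows that $R$ has a simple zero at $0$, is bounded on $0\le\operatorname{Im}\zeta\le\pi$, and is analytic in a slightly wider strip.

For $\alpha\in\mathbb C$ define

$$G_{++}=G_{--}=R,\qquad G_{\pm\mp}(\zeta)=R(\zeta)h(\pm\zeta)=\frac1{R(\zeta\pm i\pi)},$$

$$c_\pm(\alpha)=\pm i\kappa\, e^{\mp i\pi\alpha/Q},\qquad \kappa=(2\pi aR(i\pi))^{-1/2}.$$

The form factors of the exponential field, normalized to vacuum expectation value $F_0^\alpha=1$, are

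$$F_n^\alpha=\sum_{\epsilon\in\{\pm\}^n}T^\alpha_\epsilon,\qquad T^\alpha_\epsilon(\zeta)=\prod_jc_{\epsilon_j}(\alpha)\prod_{i<j}G_{\epsilon_i\epsilon_j}(\zeta_j-\zeta_i). \tag{6}$$

### 2.3 The fields and the main theorems

As in [1], a family $(F_n)$ defines a quadratic form

$$\sum_{m,n}\int\frac{d^m\theta\, d^n\eta}{m!\,n!}\,F_{m+n}(\theta+i0,\eta+i\pi-i0)\,z^\dagger(\theta_1)\cdots z^\dagger(\theta_m)z(\eta_1)\cdots z(\eta_n). \tag{7}$$

Let $\Phi_\alpha$ be this form on $\mathcal D_0$ for the family (6). The boundary values exist by Lemma 3 below. Writing $\overleftarrow\eta$ for $\eta$ in reverse order, we have for $\chi\in\mathcal D_0\cap\mathcal H_m$ and $\psi\in\mathcal D_0\cap\mathcal H_n$

$$\langle\chi,\Phi_\alpha\psi\rangle=\sum_{r=0}^{\min(m,n)}\frac{\sqrt{m!\,n!}}{r!\,(m-r)!\,(n-r)!}\int\overline{\chi(\theta,\tau)}\,F^\alpha_{m+n-2r}(\theta+i0,\overleftarrow\eta+i\pi-i0)\,\psi(\eta,\tau). \tag{8}$$

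The integral is over $\theta\in\mathbb R^{m-r}$, $\eta\in\mathbb R^{n-r}$ and $\tau\in\mathbb R^r$.

Let $\mathcal F$ be the family of all forms $\partial_\alpha^j\Phi_\alpha$ with $j\ge0$ and $\alpha\in\mathbb C$. It contains the elementary field $\varphi=\partial_\alpha\Phi_\alpha|_{\alpha=0}$. For $\Phi\in\mathcal F$ and $g\in\mathcal S(\mathbb R^2)$, put

$$\Phi(g)=\int g(x)\,U(x)\Phi U(x)^*\,d^2x .$$

Finally, let $d(\alpha)$ be the $Q$-periodic function with

$$d(\alpha)=2\operatorname{Re}\big[\alpha(Q-\alpha)\big]\qquad\text{for }0\le\operatorname{Re}\alpha\le Q .$$

**Theorem 1.** There is a constant $L_0\ge1$, depending only on $a$, such that for all $\alpha\in\mathbb C$, $L>0$ and $\chi,\psi\in\mathcal D_0\cap\mathcal H(L)$,

$$|\langle\chi,\Phi_\alpha\psi\rangle|\le e^{d(\alpha)(L+L_0)}\,\|\chi\|\,\|\psi\| .$$

**Theorem 2.** For every $a>0$ the following statements hold.

**(a) Energy bounds.** Let $\Phi=\partial^j_\alpha\Phi_\alpha$ and $d>d(\alpha)$. For $g\in\mathcal S(\mathbb R^2)$, the form $\Phi(g)$ is given by a continuous operator $\mathcal D\to\mathcal D$. For each $s\in\mathbb R$ there are $C,q$, independent of $g$, with

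$$\|\Lambda^s\Phi(g)\Lambda^{-s-d}\|\le C\big(\|g\|_1+\|\partial_0^qg\|_1\big). \tag{9}$$

**(b) Convergence.** For any $\Phi^1,\dots,\Phi^k\in\mathcal F$, the form factor series

$$\sum_{n_1,\dots,n_{k-1}\ge0}\big\langle\Omega,\Phi^1(x_1)P_{n_1}\Phi^2(x_2)\cdots P_{n_{k-1}}\Phi^k(x_k)\Omega\big\rangle$$

converges absolutely on every test function in $\mathcal S(\mathbb R^{2k})$. Its sum is the tempered $k$-point function of these fields.

**(c) Affiliation.** If $\Phi\in\mathcal F$, $O$ is a double cone and $g\in C_c^\infty(O)$, then the closure of $\Phi(g)$ is affiliated with $\mathcal A(O)$.

**(d) Wightman axioms.** The fields in $\mathcal F$ are mutually local, tempered, scalar Wightman fields on $\mathcal D$. The vacuum is cyclic for the single hermitian field $\varphi$. For real $g$, the operator $\varphi(g)$ is essentially self-adjoint on $\mathcal D$.

**(e) Local algebras.** For an open set $O$, let $\mathcal M(O)$ be the von Neumann algebra generated by the $e^{i\overline{\varphi(g)}}$ with real $g\in C_c^\infty(O)$. For every double cone $O$, the vacuum is cyclic and separating for $\mathcal M(O)$ and for $\mathcal A(O)$. Moreover $\mathcal A(O)=\mathcal M(O')'$, where $O'$ is the causal complement.

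## 3. Properties of the form factors

The following identities follow directly from the definition of $G$ and the properties of $R$. First,

$$G_{\epsilon,\sigma}(\zeta)=S(\zeta)G_{\sigma,\epsilon}(-\zeta)=G_{\sigma,\epsilon}(2\pi i-\zeta)=G_{-\sigma,-\epsilon}(\zeta)=\overline{G_{\epsilon,\sigma}(-\bar\zeta)}. \tag{10}$$

Second, for either sign $\epsilon$,

$$\begin{gathered}G_{\epsilon,-}(\zeta)\,G_{\epsilon,+}(\zeta+i\pi)=1,\qquad G_{-,\epsilon}(\zeta)\,G_{+,\epsilon}(\zeta-i\pi)=1,\\ G_{+,\epsilon}(\zeta)\,G_{-,\epsilon}(\zeta-i\pi)=S(-\zeta).\end{gathered} \tag{11}$$

Third, $c_+c_-=\kappa^2$ and $\operatorname{res}_{i\pi}G_{\mp\pm}=\pm iaR(i\pi)$, so

$$c_+c_-\operatorname*{res}_{\zeta=i\pi}G_{\mp\pm}(\zeta)=\mp\frac1{2\pi i}. \tag{12}$$

A *matching* is a set of pairwise disjoint pairs of indices.

**Lemma 3.** There is a finite decomposition

$$T^\alpha_\epsilon(\zeta)=\sum_MB_M(\zeta)\prod_{(i,j)\in M}\frac1{\cosh\frac12(\zeta_j-\zeta_i)},$$

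where $M$ runs over matchings whose pairs satisfy $\epsilon_i\ne\epsilon_j$. Each $B_M$ is analytic near the closed tube $\operatorname{Im}\zeta_1\le\dots\le\operatorname{Im}\zeta_n\le\operatorname{Im}\zeta_1+\pi$. On that tube $|B_M|\le C\exp(C\sum_j|\operatorname{Re}\zeta_j|)$, with $C$ depending on $n$ and $\alpha$.

*Proof.* The functions $R(\zeta)/\sinh(\zeta/2)$ and $G_{\pm\mp}(\zeta)\cosh(\zeta/2)$ are analytic near the strip $0\le\operatorname{Im}\zeta\le\pi$ and grow at most exponentially in it. Put $x_j=\epsilon_je^{\zeta_j}$. Then

$$T^\alpha_\epsilon=B\prod_{i<j}(x_j-x_i)^{\epsilon_i\epsilon_j},$$

where $B$ has the properties claimed for $B_M$.

Let $n_\pm$ count the signs $\pm$, and suppose $n_+\ge n_-$; the other case is symmetric. By the Cauchy–Vandermonde identity, the last product is, up to sign, an $n_+\times n_+$ determinant. Its row $i$, for $\epsilon_i=+$, has the entries $(x_i-x_j)^{-1}$ for $\epsilon_j=-$, followed by $1,x_i,\dots,x_i^{n_+-n_--1}$. Expanding this determinant proves the lemma. ∎

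The next lemma is known [10–13]. We include the proof because the exact normalization matters below.

**Lemma 4.** The functions $F_n=F_n^\alpha$ satisfy:

- **(F1)** $F_n$ is meromorphic on $\mathbb C^n$ and analytic where $\operatorname{Im}\zeta_1<\dots<\operatorname{Im}\zeta_n<\operatorname{Im}\zeta_1+\pi$.
- **(F2)** $F_n$ obeys (2) for complex arguments.
- **(F3)** $F_n(\zeta_1,\dots,\zeta_{n-1},\zeta_n+2\pi i)=F_n(\zeta_n,\zeta_1,\dots,\zeta_{n-1})$.
- **(F4)** The poles at $\zeta_j-\zeta_i=i\pi$, $i<j$, are at most simple, and
$$\operatorname*{res}_{\zeta_2-\zeta_1=i\pi}F_n=-\frac1{2\pi i}\Big(1-\prod_{j=3}^nS(\zeta_1-\zeta_j)\Big)F_{n-2}(\zeta_3,\dots,\zeta_n).$$

Moreover $F_n^0=0$ for $n\ge1$, so $\Phi_0=1$.

*Proof.* Property (F1) is clear from (6), and (F2) and (F3) follow from (10). In (F4) only $(\epsilon_1,\epsilon_2)=(-,+)$ and $(+,-)$ contribute. By (11) and (12) they give the two terms shown.

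Now let $\alpha=0$, so that $c_++c_-=0$ and $F_1^0=0$. Write $F_n^0=q_n\prod_{i<j}R(\zeta_j-\zeta_i)$, where

$$q_n=\sum_\epsilon\prod_jc_{\epsilon_j}\prod_{\epsilon_i=+,\ \epsilon_j=-}h(\zeta_j-\zeta_i).$$

This is a symmetric rational function of the variables $y_j=e^{\zeta_j}$. Fix generic $y_2,\dots,y_n$. As a function of $y_1$, it has at most simple poles, located at $\pm y_j$.

Symmetry excludes a simple pole at $y_1=y_j$. The residue at $y_1=-y_j$ vanishes by (F4): for $n=2$ because the product is empty, and for $n\ge3$ by induction. As $y_1\to\infty$ we have $q_n\to(c_++c_-)q_{n-1}=0$. By Liouville's theorem, $q_n=0$. ∎

## 4. Matrix elements as inner products of coherent states

For $\epsilon\in\{\pm\}^m$ and $\sigma\in\{\pm\}^n$, define the meromorphic function

$$K^\alpha_{\epsilon\sigma}(\theta,\eta)=T^\alpha_{(\epsilon,-\overleftarrow\sigma)}(\theta,\overleftarrow\eta+i\pi).$$

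Thus $\sum_{\epsilon,\sigma}K^\alpha_{\epsilon\sigma}(\theta,\eta)=F^\alpha_{m+n}(\theta,\overleftarrow\eta+i\pi)$. We first show that a sign-dependent choice of boundary values produces all the terms of (8) at once.

**Lemma 5.** As $\delta\downarrow0$, each kernel $K^\alpha_{\epsilon\sigma}(\theta+i\delta\epsilon,\eta-i\delta\sigma)$ converges as a distribution on $\mathbb R^{m+n}$. For $\chi,\psi$ as in (8),

$$\langle\chi,\Phi_\alpha\psi\rangle=\lim_{\delta\downarrow0}\frac1{\sqrt{m!\,n!}}\sum_{\epsilon,\sigma}\int\overline{\chi(\theta)}\,K^\alpha_{\epsilon\sigma}(\theta+i\delta\epsilon,\eta-i\delta\sigma)\,\psi(\eta)\,d\theta\,d\eta. \tag{13}$$

*Proof.* By Lemma 3, near $\mathbb R^{m+n}$ we have

$$K^\alpha_{\epsilon\sigma}=\sum_M\tilde B_M(\theta,\eta)\prod_{(i,j)\in M}\frac1{\eta_j-\theta_i},$$

with analytic $\tilde B_M$. Here $M$ runs over matchings of $\theta$-indices with $\eta$-indices whose pairs satisfy $\epsilon_i=\sigma_j$.

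The differences occurring in one matching are independent coordinates. The boundary values of each product therefore exist as tensor products of one-variable distributions. The prescription in (8) gives each denominator the form $\eta_j-\theta_i-i0$. The prescription in (13) gives $\eta_j-\theta_i-i\sigma_j0$.

For every pair with $\epsilon_i=\sigma_j=-$, substitute

$$\frac1{x+i0}=\frac1{x-i0}-2\pi i\,\delta_0(x),$$

where $\delta_0$ is the Dirac mass. The limiting kernel in (13) becomes

$$\sum_{M'}(-2\pi i)^{|M'|}\Big(\prod_{(i,j)\in M'}\delta_0(\eta_j-\theta_i)\Big)\operatorname{Res}_{M'}K^\alpha_{\epsilon\sigma}. \tag{14}$$

Here $M'$ runs over matchings whose pairs satisfy $\epsilon_i=\sigma_j=-$. The symbol $\operatorname{Res}_{M'}$ denotes the iterated residue in the variables $\eta_j-\theta_i$, $(i,j)\in M'$; it collects the terms with $M\supset M'$. The unmatched variables carry the prescription $\theta+i0$, $\eta-i0$ of (8).

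Consider the matching

$$M_r=\{(m,n),(m-1,n-1),\dots,(m-r+1,n-r+1)\}.$$

The arguments $\theta_m$ and $\eta_n+i\pi$ are adjacent in $T^\alpha$ and carry the signs $(-,+)$. By the first two identities in (11), their factors with every other argument cancel at $\eta_n=\theta_m$. By (12), their remaining contribution to the residue is $-1/2\pi i$. Iterating, we get

$$(-2\pi i)^r\operatorname{Res}_{M_r}K^\alpha_{\epsilon\sigma}=K^\alpha_{\epsilon'\sigma'}(\theta_1,\dots,\theta_{m-r},\eta_1,\dots,\eta_{n-r}),$$

where $\epsilon',\sigma'$ are the remaining signs. After summation over these signs, $M_r$ contributes exactly the $r$-th integral in (8).

By (10), exchanging two adjacent pairs $(\theta_i,\epsilon_i)$ multiplies $K^\alpha$ by a factor $S$ that is analytic near the real axis. By (2), it multiplies $\bar\chi$ by the inverse factor. The same holds for the pairs $(\eta_j,\sigma_j)$ and $\psi$. Hence, after summation over signs, all matchings of size $r$ in (14) contribute equally.

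There are $\binom mr\binom nr r!$ such matchings. Dividing this number by $\sqrt{m!\,n!}$ gives the coefficient in (8). ∎

Let $\Gamma$ be the symmetric Fock space over $L^2(\mathbb R,dk)$. Its exponential vectors satisfy $\langle\mathbf e(u),\mathbf e(u')\rangle=e^{\langle u,u'\rangle}$. For $\sigma=\pm$ put

$$u_\sigma(\zeta)(k)=\sigma\sqrt{w(k)}\,e^{\sigma\pi k/2}e^{-ik\zeta}.$$

By (3), this function lies in $L^2$ when $\zeta\in\mathbb R-i\sigma\delta$ with $0<\delta<\pi$.

Let $\zeta\in\mathbb R-i\epsilon\delta$, $\zeta'\in\mathbb R-i\sigma\delta$ and $\beta=\zeta'-\bar\zeta$. By (4),

$$e^{\langle u_\epsilon(\zeta),u_\sigma(\zeta')\rangle}=\begin{cases}1/R(-\beta),&\epsilon=\sigma=+,\\ 1/R(\beta),&\epsilon=\sigma=-,\\ R(\beta+i\pi),&\epsilon\ne\sigma.\end{cases}$$

In all three cases this says

$$e^{\langle u_\epsilon(\zeta),u_\sigma(\zeta')\rangle}=G_{\epsilon,-\sigma}(\zeta'+i\pi-\bar\zeta). \tag{15}$$

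For small $\delta>0$, $\sigma\in\{\pm\}^n$ and $\zeta\in\mathbb R^n-i\delta\sigma$, define

$$v^\alpha_\sigma(\zeta)=\prod_jc_{-\sigma_j}(\alpha)\prod_{i<j}G_{\sigma_i\sigma_j}(\zeta_i-\zeta_j)\;\mathbf e\Big(\sum_ju_{\sigma_j}(\zeta_j)\Big).$$

Define $V^\delta_\alpha:\mathcal D_0\to\Gamma$ by

$$V^\delta_\alpha\psi=\sum_n\frac1{\sqrt{n!}}\sum_{\sigma\in\{\pm\}^n}\int\psi_n(\eta)\,v^\alpha_\sigma(\eta-i\delta\sigma)\,d\eta .$$

The sums are finite, and the integrands are continuous with compact support.

**Proposition 6.** For $\chi,\psi\in\mathcal D_0$,

$$\langle\chi,\Phi_\alpha\psi\rangle=\lim_{\delta\downarrow0}\langle V^\delta_{\bar\alpha}\chi,V^\delta_\alpha\psi\rangle. \tag{16}$$

In particular, the adjoint form of $\Phi_\alpha$ is $\Phi_{\bar\alpha}$, and

$$\lim_{\delta\downarrow0}\|V_0^\delta\psi\|=\|\psi\|. \tag{17}$$

*Proof.* We claim that

$$\langle v^{\bar\alpha}_\epsilon(\zeta),v^\alpha_\sigma(\zeta')\rangle=K^\alpha_{\epsilon\sigma}(\bar\zeta,\zeta').$$

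The constants agree because $\overline{c_{-\epsilon}(\bar\alpha)}=c_\epsilon(\alpha)$. The factors within the first group of variables agree because $\overline{G_{\epsilon_i\epsilon_j}(\zeta_i-\zeta_j)}=G_{\epsilon_i\epsilon_j}(\bar\zeta_j-\bar\zeta_i)$. Those within the second group agree because $G_{\sigma_i,\sigma_j}=G_{-\sigma_j,-\sigma_i}$. The mixed factors agree by (15).

Now (16) is Lemma 5. Equation (17) follows from (16) and $\Phi_0=1$. ∎

## 5. Proof of Theorem 1

Fix $L>0$ and $\chi,\psi\in\mathcal D_0\cap\mathcal H(L)$.

**Step 1: a displacement vector.** Choose an even function $\rho\in C_c^\infty(\mathbb R)$ that equals 1 on $[-L,L]$, is supported in $[-L-1,L+1]$, and satisfies $0\le\rho\le1$ and $|\rho'|\le2$. Write $\rho(\eta)=\int\check\rho(k)e^{-ik\eta}dk$, so that $\check\rho$ is a real, even Schwartz function. Put

$$\xi(k)=\frac{\check\rho(k)}{\sqrt{w(k)}\,\cosh(\pi k/2)} .$$

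The function $1/(w(k)\cosh^2(\pi k/2))$ is smooth and even, and by (3) it is $O(|k|)$ at infinity. It is therefore at most $4Q^2/\pi+Ck^2$, with $C$ depending only on $a$. By Plancherel's theorem,

$$\|\xi\|^2\le\frac1{2\pi}\Big(\frac{4Q^2}\pi\|\rho\|_2^2+C\|\rho'\|_2^2\Big)\le\frac{4Q^2}{\pi^2}(L+L_0), \tag{18}$$

where $L_0\ge1$ depends only on $a$.

As $\delta\downarrow0$, dominated convergence gives

$$\langle\xi,u_\sigma(\eta-i\sigma\delta)\rangle=\sigma\int\check\rho(k)\frac{e^{\sigma(\pi/2-\delta)k}}{\cosh(\pi k/2)}e^{-ik\eta}dk\;\longrightarrow\;\sigma\rho(\eta)+i\nu(\eta), \tag{19}$$

uniformly in $\eta$ together with all derivatives. Here

$$\nu(\eta)=-\int\check\rho(k)\tanh(\pi k/2)\sin(k\eta)\,dk$$

is smooth, real and independent of $\sigma$.

**Step 2: imaginary exponents.** Let $\alpha=iy$ with $y$ real, and put $s=\pi y/Q$. Then $c_\epsilon(iy)=e^{s\epsilon}c_\epsilon(0)$, so

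$$K^{iy}_{\epsilon\sigma}=e^{s\sum_i\epsilon_i-s\sum_j\sigma_j}K^0_{\epsilon\sigma}. \tag{20}$$

Let $W$ be the unitary Weyl operator on $\Gamma$ that displaces by $s\xi$. It satisfies

$$\langle\mathbf e(u),W\mathbf e(u')\rangle=e^{-s^2\|\xi\|^2/2}\,e^{s\langle u,\xi\rangle-s\langle\xi,u'\rangle}\,\langle\mathbf e(u),\mathbf e(u')\rangle .$$

Insert $e^{s^2\|\xi\|^2/2}W$ between $v^0_\epsilon(\theta-i\delta\epsilon)$ and $v^0_\sigma(\eta-i\delta\sigma)$. This multiplies their inner product by a smooth function. By (19), that function converges with all derivatives to

$$\prod_ie^{s\epsilon_i\rho(\theta_i)-is\nu(\theta_i)}\prod_je^{-s\sigma_j\rho(\eta_j)-is\nu(\eta_j)} .$$

The inner products converge as distributions by Lemma 5, so we may pass to the limit in the product.

On the supports of $\chi$ and $\psi$ we have $\rho=1$, so the real exponentials reproduce (20). To cancel the phases, let $Y$ multiply each wave function by $\prod_je^{is\nu(\theta_j)}$. This is a unitary operator on $\mathcal H$ that preserves $\mathcal D_0\cap\mathcal H(L)$. Lemma 5 now gives

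$$\langle\chi,\Phi_{iy}\psi\rangle=e^{s^2\|\xi\|^2/2}\lim_{\delta\downarrow0}\big\langle V_0^\delta Y^{-1}\chi,\;W\,V_0^\delta Y\psi\big\rangle .$$

By the Cauchy–Schwarz inequality, (17) and (18),

$$|\langle\chi,\Phi_{iy}\psi\rangle|\le e^{2y^2(L+L_0)}\|\chi\|\,\|\psi\|. \tag{21}$$

**Step 3: interpolation.** Since $c_\pm(\alpha+Q)=-c_\pm(\alpha)$, we have

$$\Phi_{\alpha+Q}=(-1)^N\Phi_\alpha(-1)^N. \tag{22}$$

So (21) also holds for $\Phi_{Q+iy}$.

The function $\langle\chi,\Phi_\alpha\psi\rangle$ is a Laurent polynomial in $e^{i\pi\alpha/Q}$. For $\alpha=x+iy$ we have $\operatorname{Re}[\alpha(Q-\alpha)]=x(Q-x)+y^2$. Hence the entire function

$$e^{-2(L+L_0)\alpha(Q-\alpha)}\langle\chi,\Phi_\alpha\psi\rangle$$

is bounded on the strip $0\le\operatorname{Re}\alpha\le Q$, and its modulus is at most $\|\chi\|\|\psi\|$ on both boundary lines. The three-lines theorem proves Theorem 1 in this strip. Equation (22) extends it to all $\alpha$. ∎

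## 6. Proof of Theorem 2

Fix $\Phi=\partial_\alpha^j\Phi_\alpha$ and $d>d(\alpha)$, and write $F_n=\partial_\alpha^jF_n^\alpha$. The function $d(\cdot)$ is continuous. Theorem 1 and Cauchy's estimate on a small circle around $\alpha$ therefore give

$$|\langle\chi,\Phi\psi\rangle|\le Ce^{dL}\|\chi\|\,\|\psi\|,\qquad\chi,\psi\in\mathcal H(L), \tag{23}$$

where the form has been extended by continuity.

### 6.1 Energy bounds: part (a)

Let $\Pi_i$ be the spectral projection of $\Lambda$ for $[2^i,2^{i+1})$, $i\ge0$. Its range lies in $\mathcal H((i+2)\log2)$. By (23),

$$\|\Pi_i\Phi(g)\Pi_l\|\le C\,2^{d\max(i,l)}\|g\|_1. \tag{24}$$

If $X=\Pi_iX\Pi_l$ and $i\ge l+2$, then

$$\|[\Lambda,X]\|\ge\|\Lambda X\|-\|X\Lambda\|\ge2^{i-1}\|X\| .$$

The case $l\ge i+2$ is symmetric. On each block, $[\Lambda,\Phi(g)]=i\Phi(\partial_0g)$. Iterating, we obtain for every $q$

$$\|\Pi_i\Phi(g)\Pi_l\|\le C_q\,2^{(d-q)\max(i,l)}\|\partial_0^qg\|_1\qquad(|i-l|\ge2).$$

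Now consider the blocks of $\Lambda^s\Phi(g)\Lambda^{-s-d}$. Those with $|i-l|\le1$ are uniformly bounded by (24), so they sum to a bounded operator. The norms of the others are summable when $q$ is large. This proves (9), and hence (a).

By Proposition 6, the adjoint of $\Phi(g)$ extends $\Phi^\dagger(\bar g)$, where $\Phi^\dagger\in\mathcal F$ is the same derivative evaluated at $\bar\alpha$. Thus $\Phi(g)$ is closable and $\varphi$ is hermitian.

The $F_n$ depend only on differences of rapidities, so the form $\Phi$ is boost invariant. This gives Poincaré covariance on $\mathcal D_0$, and by continuity on $\mathcal D$.

### 6.2 Convergence: part (b)

The projection $P_n$ commutes with $\Lambda$, and $\|P_n\Lambda^{-s}\|\le(1+n)^{-s}$ for $s\geq0$. By repeated use of (9), for each $s\geq 0$ there is a Schwartz seminorm $|\cdot|_s$ with

$$\big|\langle\Omega,\Phi^1(g_1)P_{n_1}\cdots P_{n_{k-1}}\Phi^k(g_k)\Omega\rangle\big|\le\prod_{i=1}^k|g_i|_s\prod_{i=1}^{k-1}(1+n_i)^{-s}.$$

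By the Schwartz kernel theorem, the same decay holds for general test functions, with a seminorm on $\mathcal S(\mathbb R^{2k})$ independent of the $n_i$. Taking $s=2$ gives absolute convergence to a tempered distribution. The sum is the $k$-point function, because $\sum_nP_n\psi$ converges to $\psi$ in $\mathcal D$ for every $\psi\in\mathcal D$.

### 6.3 Affiliation: part (c)

We use the following published result. It combines [1, Thm. 2.2], which restates [2, Thm. 5.4], with [1, Prop. 3.5(b)], for the indicatrix $\omega(E)=d\log(1+E)$.

Let $O_r=\{|x^0|+|x^1|<r\}$, and let $\mathcal H^d$ be the space of finite-particle vectors in $\operatorname{dom}\Lambda^d$. Put $I^n_+=\{0<\lambda_1<\dots<\lambda_n<\pi\}$ and $I^n_-=I_+^n-(\pi,\dots,\pi)$.

**Locality criterion (Bostelmann–Cadamuro).** *Suppose a family $(\tilde F_n)$ satisfies (F1)–(F4) and the following two conditions.*

- **(F5)** *Each of the kernels $\tilde F_{m+n}(\theta+i0,\eta+i\pi-i0)$ and $\tilde F_{m+n}(\theta-i\pi+i0,\eta-i0)$ defines a bounded operator $L^2(\mathbb R^n)\to L^2(\mathbb R^m)$ after multiplication by $(1+E(\theta))^{-d}$, and also after multiplication by $(1+E(\eta))^{-d}$.*
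- **(F6)** *For each $n$ there is a constant $C$ such that on $\mathbb R^n+iI^n_\pm$,*
$$|\tilde F_n(\zeta)|\le C\operatorname{dist}(\operatorname{Im}\zeta,\partial I^n_\pm)^{-n/2}\prod_je^{r|\operatorname{Im}\sinh\zeta_j|+C|\operatorname{Re}\zeta_j|}.$$

*Then (7) defines a form $A$ on $\mathcal H^d$. It commutes weakly with $\phi(f)$ for all $f\in C_c^\infty$ supported in the left component of $O_r'$.*

*Suppose also that $A$ is the form of a closed operator $\bar A$ with core $\mathcal H^d$, that $\mathcal H^d\subset\operatorname{dom}\bar A^*$, and that $e^{i\overline{\phi(f)}}\mathcal H^d\subset\operatorname{dom}\bar A$ for all real $f\in C_c^\infty(\mathbb R^2)$. Then $\bar A$ is affiliated with $\mathcal A(O_r)$.*

By covariance we may assume $O=O_r$. We apply the criterion to $\tilde F_n(\zeta)=\hat g(p(\zeta))F_n(\zeta)$.

**Conditions (F1)–(F4).** These conditions are linear, so they survive differentiation in $\alpha$. The factor $\hat g(p(\zeta))$ is entire, symmetric and $2\pi i$-periodic. It does not change when a pair with $\zeta_2=\zeta_1+i\pi$ is deleted. Lemma 4 therefore gives (F1)–(F4).

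**Condition (F6).** Since $|\operatorname{Im}\cosh\zeta|\le|\operatorname{Im}\sinh\zeta|$ and $\operatorname{supp}g\subset O_r$,

$$|\hat g(p(\zeta))|\le\|g\|_1\prod_je^{r|\operatorname{Im}\sinh\zeta_j|}.$$

Each term in Lemma 3 has at most $n/2$ denominators. For $\lambda=\operatorname{Im}\zeta\in I^n_\pm$, each denominator satisfies

$$\big|\cosh\tfrac12(\zeta_j-\zeta_i)\big|\ge\cos\tfrac12(\lambda_j-\lambda_i)\ge\pi^{-1}\operatorname{dist}(\lambda,\partial I^n_\pm).$$

Differentiation in $\alpha$ only multiplies each $T^\alpha_\epsilon$ by a constant. This proves (F6).

**Condition (F5).** Let $\mathsf F_{mn}$ be the kernel $F_{m+n}(\theta+i0,\overleftarrow\eta+i\pi-i0)$. We claim that its operator norm between functions supported in $[-L,L]^n$ and $[-L,L]^m$ is at most $C_{mn}e^{dL}$.

By (F2) it suffices to test it on functions satisfying (2). For such functions, the $r=0$ term of the analogue of (8) for $\Phi$ is a constant multiple of the matrix element of $\mathsf F_{mn}$. The left side of that formula is bounded by (23). The terms with $r\ge1$ are matrix elements of $\mathsf F_{m-r,n-r}\otimes1$. The claim follows by induction on $\min(m,n)$.

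The $F_n$ are invariant under a common shift of all arguments. Up to the order of the variables, the two kernels in (F5) are thus $\hat g(\pm(p(\theta)-p(\eta)))\,\mathsf F_{mn}$. The dyadic argument of §6.1 applies to them on the unsymmetrized $L^2$ spaces. Its cases $s=-d$ and $s=0$ give (F5).

**Domains.** By (9), the closure $\overline{\Phi(g)}$ and its adjoint are defined on $\operatorname{dom}\Lambda^d$, and $\mathcal H^d$ is a core for $\overline{\Phi(g)}$. The form of this closure agrees with $A$ on $\mathcal D_0$. By (9) and (F5), they then agree on $\mathcal H^d$.

The standard creation and annihilation estimates [1, proof of Prop. 3.4] give

$$\|\Lambda^s\phi(f)\psi\|\le C_{f,s}\|(N+1)^{1/2}\Lambda^s\psi\|\qquad(s\ge0). \tag{25}$$

If $\psi\in\mathcal H^d$ has at most $n$ particles, it follows that

$$\|\Lambda^d\phi(f)^k\psi\|\le C_{f,d}^k\sqrt{(n+k)!/n!}\;\|\Lambda^d\psi\| .$$

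So the exponential series for $e^{i\overline{\phi(f)}}\psi$ converges in the graph norm of $\Lambda^d$. Its sum lies in $\operatorname{dom}\Lambda^d\subset\operatorname{dom}\overline{\Phi(g)}$. All hypotheses of the criterion hold, which proves (c).

By (25) and $N\le H$, the operator $\phi(f)$ is continuous on $\mathcal D$. The weak commutativity in the criterion therefore extends to

$$[\phi(f),\Phi(g)]=0\quad\text{on }\mathcal D, \tag{26}$$

whenever $g\in C_c^\infty(O)$ and $f\in C_c^\infty$ is supported in the left component of $O'$.

### 6.4 Wightman axioms: part (d)

The spectrum condition and uniqueness of the vacuum are properties of $U$. The invariant domain, temperedness, hermiticity and covariance were obtained in §6.1. It remains to prove locality, cyclicity and self-adjointness.

**Locality.** Let $A_1,A_2$ be closures of fields smeared in spacelike separated double cones. By (c), the bounded truncations $A_{i,n}=A_i1_{[0,n]}(|A_i|)$ lie in commuting algebras. On $\mathcal D$ we have $A_{i,n}\to A_i$ and $A_{i,n}^*\to A_i^*$ strongly. Hence

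$$\langle A_1^*\chi,A_2\psi\rangle=\langle A_2^*\chi,A_1\psi\rangle\qquad(\chi,\psi\in\mathcal D).$$

Since $\mathcal D$ is invariant, $[A_1,A_2]=0$ on $\mathcal D$. Partitions of unity and (9) extend this to all test functions with spacelike separated supports.

**Cyclicity.** Let $\mathcal P$ be the unital algebra generated by all $\varphi(g)$. Let $\mathcal P(O)$ be the unital subalgebra generated by those with $g\in C_c^\infty(O)$. Let $\mathcal K$ be the closure of $\mathcal P\Omega$ in the topology of $\mathcal D$.

We first note that $\mathcal P(O)\Omega$ is dense in $\mathcal K$ for every double cone $O$. This is the Reeh–Schlieder argument [16]. Suppose a continuous linear functional $\ell$ on $\mathcal D$ annihilates $\mathcal P(O)\Omega$. By the spectrum condition, the tempered distribution $\ell(\varphi(x_1)\cdots\varphi(x_n)\Omega)$ is the boundary value of a function analytic in a tube. It vanishes on $O^n$, so it vanishes identically. The Hahn–Banach theorem gives the claim.

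Next we show that $\phi(f)\mathcal K\subset\mathcal K$ for every $f\in C_c^\infty(\mathbb R^2)$. Since $F_1^\alpha=2\kappa\sin(\pi\alpha/Q)$, the one-particle form factor of $\varphi$ is the nonzero constant $c=2\pi\kappa/Q$. Choose $\gamma\in C_c^\infty((0,4))$ with $\gamma(1)=1$, and define $g\in\mathcal S(\mathbb R^2)$ by

$$\hat g(p)=\frac{\gamma(p\cdot p)\,\hat f(p)}{2\pi c} .$$

Because $p(\theta)\cdot p(\theta)\ge4$ for two or more particles, $\varphi(g)\Omega=f^+=\phi(f)\Omega$.

Choose $O$ spacelike to the right of $\operatorname{supp}f$. For $X\in\mathcal P(O)$, equation (26) gives

$$\phi(f)X\Omega=X\phi(f)\Omega=X\varphi(g)\Omega\in\mathcal K .$$

The vectors $X\Omega$ are dense in $\mathcal K$, and $\phi(f)$ is continuous on $\mathcal D$. So $\phi(f)\mathcal K\subset\mathcal K$.

Thus $\mathcal K$ contains every vector $\phi(f_1)\cdots\phi(f_n)\Omega$. These vectors span a dense subspace of $\mathcal H$, by induction on the particle number and the density of the functions $f^+$ in $L^2(\mathbb R)$. We conclude that

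$$\mathcal P(O)\Omega\ \text{ is dense in }\mathcal H\text{ for every double cone }O. \tag{27}$$

**Self-adjointness.** Since $d(0)=0$, we may take $d=1$ in (9) for $\varphi$. The cases $s=0$ and $s=-\frac12$ show that $\varphi(g)\Lambda^{-1}$ and $\Lambda^{-1/2}[\Lambda,\varphi(g)]\Lambda^{-1/2}$ are bounded. Nelson's commutator theorem [15, Thm. X.37] gives essential self-adjointness for real $g$.

### 6.5 Local algebras: part (e)

Let $O$ be a double cone. By (c), $\mathcal M(O)\subset\mathcal A(O)$.

The projection $e$ onto $\overline{\mathcal M(O)\Omega}$ lies in $\mathcal M(O)'$. It therefore commutes with $\overline{\varphi(g)}$ for real $g\in C_c^\infty(O)$. So $\mathcal P(O)$ preserves $\mathcal D\cap e\mathcal H$, and (27) gives $e=1$. Thus $\Omega$ is cyclic for $\mathcal M(O)$ and $\mathcal A(O)$. It is separating because both algebras lie in a wedge algebra.

Let $\mathcal W$ be a wedge. Every compact subset of $\mathcal W$ lies in a double cone inside $\mathcal W$, so $\mathcal M(\mathcal W)\subset\mathcal A(\mathcal W)$. This subalgebra has $\Omega$ as a cyclic vector. It is invariant under the boosts of $\mathcal W$, which form the modular group of $\mathcal A(\mathcal W)$. By Takesaki's theorem [17], $\mathcal M(\mathcal W)=\mathcal A(\mathcal W)$.

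Finally, let $\mathcal W_1,\mathcal W_2$ be the two components of $O'$. Any real $g\in C_c^\infty(O')$ splits as $g_1+g_2$ with $g_i\in C_c^\infty(\mathcal W_i)$. The self-adjoint operators $\overline{\varphi(g_i)}$ commute strongly, and by (d) the closure of their sum is $\overline{\varphi(g)}$. Hence

$$\mathcal M(O')=\mathcal M(\mathcal W_1)\vee\mathcal M(\mathcal W_2)=\mathcal A(\mathcal W_1)\vee\mathcal A(\mathcal W_2).$$

Taking commutants gives $\mathcal M(O')'=\mathcal A(O)$. This completes the proof of Theorem 2. ∎

## 7. Remarks

**Descendant fields.** In [1] the form factors are also multiplied by polynomials in the odd power sums $\sum_je^{s\zeta_j}$, $s\in2\mathbb Z+1$. One such factor replaces $\Phi$ by $[I_s,\Phi]$, where $I_s$ multiplies by $\sum_je^{s\theta_j}$. Since $0\le I_s\le(2H)^{|s|}$, this only raises the exponent in (24) from $d$ to $d+|s|$. The factor also preserves (F1)–(F4) and (F6). So parts (a)–(c) of Theorem 2 and mutual locality extend to these descendants, with the larger exponent.

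**Scope.** The proof uses the positivity of $w$, and it does not cover arbitrary scattering functions. Part (b) concerns the fields in $\mathcal F$ and the descendants above, whereas [7, 8] allow a wider class of solutions of the form factor equations. We do not prove the split property at small distances. Nor do we identify the theory with the one obtained from the Euclidean sinh-Gordon measure, studied for instance in [18].
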